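\documentclass[aps,prb,amsmath,amssymb,twocolumn,a4paper]{revtex4}
\newcommand{\tm}{\mathsf{t}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}

\title{Persistent current after a flux quench in a chain of repulsively interacting spinless fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the half-filled chain of spinless fermions (the XXZ chain), prepared in its ground state with a flux $\theta$ per bond that is then removed suddenly. Simulations have suggested that the resulting current survives in the gapless phase, but that for repulsive interactions it falls well below the linear response value even for a weak flux. We prove that, for every repulsive interaction inside the gapless phase and small enough $\theta$, the coarse-grained current equals $D\theta+O(\theta^{1+\delta}\ln^5\theta^{-1})$ uniformly for all times. Here $D$ is the zero-temperature Drude weight and $\delta>0$ is explicit. The current therefore persists, and the limits of long time and weak flux commute. The proof assumes neither a generalized Gibbs ensemble nor the string hypothesis, and it is not restricted to roots of unity. It identifies the current of any translation-invariant low-energy state with the conserved particle density of a dual state.
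\end{abstract}

\maketitle

\section{Introduction}

Whether a current can flow forever in an isolated interacting system is a basic question of nonequilibrium physics. The flux quench poses it in a simple form: a pulse of electric field sets the ground state in motion, and the system is then left alone. On a lattice, Umklapp processes can degrade the current. Linear response (LR) theory nevertheless predicts that a part proportional to the Drude weight remains~\cite{MPP}. That prediction takes the weak-flux limit before the long-time limit. A fixed flux, however small, deposits a finite energy density, and the excitations it creates have an unlimited time to act.

For the XXZ chain this quench was simulated by Nakagawa, Misguich and Oshikawa~\cite{NMO}, up to times of order $100$. Their extrapolated current is nonzero in the gapless phase. For attractive interactions it approaches the LR value as the flux decreases. For strong repulsion it stays far from that value down to the weakest flux studied, $\pi/30$ per bond. They proposed using integrability to determine the long-time current.

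Several related results are now available. A generalized Gibbs ensemble with a persistent current was constructed at roots of unity and evaluated for matrix-product initial states~\cite{DCD}, with the flux quench mentioned as a further application. Nonlinear Drude weights were computed for adiabatic flux insertion~\cite{NLDW} and within hydrodynamics~\cite{Fava}. Rigorous results include ballistic transport at high temperature~\cite{PI,Takasan} and, at weak coupling, the zero-temperature Drude weight and the response to slow perturbations~\cite{MP}. To our knowledge, the survival of the current after a nonzero flux quench has not been established at any interacting point.

In this paper we prove it throughout the interior of the repulsive gapless phase, and show that LR theory is asymptotically exact uniformly in time. The deviations seen in Ref.~\onlinecite{NMO} must therefore disappear as the flux decreases.

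Our tools have earlier origins. The inversion relation is due to Stroganov and Baxter~\cite{Baxter}. Its use for quasi-local charges, and the relation of these charges to holes, come from Ref.~\onlinecite{IMP}. Flux derivatives of transfer matrices were used to bound infinite-temperature transport in Ref.~\onlinecite{Takasan}. Our duality is built from the Lax operator of Ref.~\onlinecite{BS}, and is closely related to the lattice T-dualities of Ref.~\onlinecite{Tdual}. The new step is an estimate of the charge that transfer matrices transport in an arbitrary low-energy state.

Section~\ref{Model} defines the quench and states the result. Section~\ref{Results} proves it, and Sec.~\ref{Conclusion} discusses what remains open. Two appendices contain the estimates on the transfer matrix and on the ground state.

\section{\label{Model}Flux quench}

After the quench the Hamiltonian is
\begin{equation}
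H=-\frac12\sum_x(c_x^\dagger c_{x+1}+\text{h.c.})-\Delta\sum_x\tilde n_x\tilde n_{x+1},
\end{equation}
with $\tilde n_x=c_x^\dagger c_x-1/2$. We take $-1<\Delta<0$ and put
\begin{equation}
\mu=\arccos(-\Delta),\quad \nu=\frac{\mu}{\pi}<\frac12,\quad v=\frac{\pi\sin\mu}{2\mu}.
\end{equation}
A Jordan-Wigner transformation and a rotation of every other spin give $H=\sum_xh_{x,x+1}$, where $S^z_x=\tilde n_x$ and
\begin{equation}
h_{12}=S^x_1S^x_2+S^y_1S^y_2+\cos\mu\,S^z_1S^z_2 .
\end{equation}
The bond current $j_x$ obeys $i[H,S^z_x]=j_{x-1}-j_x$.

On a ring of even length $N$ the ground state $\Omega$ is unique~\cite{AL}. We call its energy $E_0$ and set $e_0=\lim E_0/N$. Let $\omega_0$ be any limit of these states as $N\to\infty$.

{\it Flux quench} -- The initial state $\omega_\theta$ is obtained from $\omega_0$ by the twist $\exp(i\theta\sum_xxS^z_x)$, as in Ref.~\onlinecite{NMO}. It is translation invariant and half filled, and its energy density obeys $e-e_0\le\theta^2$. We study
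\begin{equation}
J(t)=\omega_\theta(j_0(t)),\qquad F(t)=\int_0^tJ(t')\,dt' .
\end{equation}
The thermodynamic limit is thus taken first.

The LR function is $D(t)=\partial_\theta J(t)|_{\theta=0}$. By the Kubo formula it is the limit of $D_N+\sum_aw_a\cos[(E_a-E_0)t]$, where $w_a\ge0$ and $D_N$ is the curvature of $E_0/N$ with respect to the flux per bond. Hence its average $\bar D(T)$ over $[0,T]$ converges as $T\to\infty$. The limit $D$ is the Drude weight, and
\begin{equation}
D\ge\lim_{N\to\infty}D_N=\frac{v}{2(\pi-\mu)},\label{SS}
\end{equation}
where the equality is the result of Shastry and Sutherland~\cite{SS}.

{\it Main result} -- Let $-1<\Delta<0$, $\delta=\mu/(32\pi)$ and $\tau=\lceil\theta^{-2\delta}\rceil\theta^{-1+\delta}$. There are positive constants $C$ and $\theta_*$, depending only on $\Delta$, such that for $0<\theta<\theta_*$
\begin{equation}
\sup_t\left|\frac1\tau\int_t^{t+\tau}\!J(t')\,dt'-D\theta\right|\le C\theta^{1+\delta}\ln^5\frac1\theta ,\label{main}
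\end{equation}
and
\begin{equation}
D=\frac{\pi\sin\mu}{4\mu(\pi-\mu)}.\label{Dvalue}
\end{equation}

Every limit point of $F(t)/t$ as $t\to\infty$ therefore lies within the same distance of $D\theta$. So does $J(\infty)$, if it exists.

Besides Eq.~\eqref{SS}, we use two Bethe ansatz results of Yang and Yang~\cite{YY}. One is the value of $e_0$, recalled in Appendix~\ref{AppT}. The other is the lowest energy density at $\langle S^z\rangle=m$,
\begin{equation}
e(m)=e_0+v(\pi-\mu)m^2+o(m^2).\label{YY}
\end{equation}
Equations~\eqref{SS} and \eqref{YY} serve only to evaluate $D$.

\section{\label{Results}Analytical Results}

The proof has two parts. We first show that the charge transported during a time $\tau$ is nearly the same in all time windows. We then compute it in the first window, which is already too long for LR theory to apply directly.

Constants, including those implied by $O$, $\lesssim$ and $\asymp$, depend only on $\mu$. We write $\Lambda=\ln^2(1/\theta)$. Errors smaller than every power of $\theta$ are called negligible and are usually omitted.

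\subsection{Transfer matrices and transported charge}

Let $R(y)$ be the six-vertex matrix with weights
\begin{equation}
\big(\sinh(\nu y+i\mu),\ \sinh\nu y,\ i\sin\mu\big)/\kappa(y),
\end{equation}
where $\kappa$ is given in Eq.~\eqref{kappa}. It is unitary for real $y$, and $R(0)$ is the permutation. For an auxiliary spin $a$, the monodromy matrix $T_a(y)=R_{an}(y)\cdots R_{a1}(y)$ satisfies
\begin{equation}
R_{ab}(y-y')T_a(y)T_b(y')=T_b(y')T_a(y)R_{ab}(y-y').\label{RTT}
\end{equation}
On a ring with flux $\Phi$ on one bond, the transfer matrices $\tm(y)=\tr_a[e^{i\Phi\sigma^z_a/2}T_a(y)]$ commute. We denote a joint eigenvalue by $\lambda(y)$. Appendix~\ref{AppT} proves the following properties.

(i) One has $\tm(y)^\dagger=\tm(\bar y-i\pi)$, and $\|\tm(y)\|\le2$ in the strip $-\pi\le\im y\le0$. The operator $\tm(0)$ translates to the right, and $iv\,\tm(0)^{-1}\tm'(0)=H-Ne_0$.

(ii) Let $|\im y|\le\pi/2$, so that $\zeta=\tanh(y/2)$ lies in the unit disc. Then
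\begin{equation}
T_a^{-1}\sigma_a^\alpha T_a=P^\alpha+\sum_\beta M^{\alpha\beta}\sigma_a^\beta,\quad \|M^{\alpha\beta}\|\lesssim|\zeta|^n,\label{mix}
\end{equation}
where $P^\alpha$ and $M^{\alpha\beta}$ act on the chain. Moreover
\begin{equation}
\|\tm(y-i\pi)\tm(y)-1\|\lesssim|\zeta|^N.\label{inv}
\end{equation}

(iii) Let $N$ be large and $x$ real, with $Ne^{-|x|}\ge\ln^2N$. Let $X(x;\Phi)$ be the Hermitian part of $i\tm(x)^{-1}\tm'(x)$. Then $\|X(x;\Phi)-X(x;0)\|\lesssim1$. If a translation-invariant state of energy density $e$ is restricted to $N$ sites, which are closed into a ring, then
\begin{equation}
\langle X(x;\Phi)\rangle\le C+Ne^{|x|}(e-e_0)/v.\label{count}
\end{equation}
For each joint eigenvector there is a point $y_0$ with $\im y_0=-\pi/2$ and $|\re y_0-x|\le1/10$ at which
\begin{equation}
1+\ln\frac{2}{|\lambda(y_0)|}\lesssim C+X(x;\Phi).\label{lower}
\end{equation}

(iv) Let $\Phi=0$, let $y$ be real, and let $Ee^{|y|}$ be small. As $N\to\infty$, uniformly over eigenvectors with $E_a-E_0\le E$,
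\begin{equation}
\lambda(y)^2=\exp\big[-2i(E_+e^y-E_-e^{-y})+O(E^3e^{3|y|})\big].\label{spec}
\end{equation}
The numbers $E_\pm\ge0$ do not depend on $y$, and $v(E_++E_-)=E_a-Ne_0+O(E^3)$.

Physically, the zeros of $\lambda$ on the line $\im y=-\pi/2$ are spinons, and $X(x)$ counts those with energy of order $e^{-|x|}$.

For a product $g$ of transfer matrices and time evolutions, define
\begin{equation}
Q(g)=-ig^{-1}\partial_\Phi g\big|_{\Phi=0}.
\end{equation}
This is the charge that $g$ transports across the bond carrying the flux. Indeed, moving the flux by a gauge transformation gives $g^{-1}S^z_xg-S^z_x=Q_{x-1}-Q_x$. We have $Q(e^{-itH})=\int_0^tj(t')dt'$ and
\begin{equation}
Q(gg')=Q(g')+g'^{-1}Q(g)g'.\label{cocycle}
\end{equation}

For real $y$, $|\zeta|^n\le\exp(-2ne^{-|y|})$. By Eq.~\eqref{mix}, the auxiliary spin therefore forgets its initial state over a length $e^{|y|}$. As the left end of $T_a$ recedes, $T_a^{-1}\sigma^z_aT_a$ converges to an operator $P(y)$ of the chain alone. Likewise $T_a^{-1}OT_a$ converges to an operator $\alpha_y(O)$ for local $O$. Up to negligible tails, $\alpha_y$ enlarges supports by $\Lambda e^{|y|}$.

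On a long ring, the trace of $OT_a=T_a\alpha_y(O)$ gives $\tm^{-1}O\tm=\alpha_y(O)$, and similarly $Q(\tm(y))=P(y)/2$. Hence
\begin{equation}
Q(\tm(y)^k)=\frac12\sum_{l=0}^{k-1}\alpha_y^l(P(y)),\label{Qk}
\end{equation}
which is also defined on the infinite chain.

We now fix the scales:
\begin{equation}
\begin{gathered}
\tau_0=\theta^{-1+\delta},\qquad l_0=2\lceil\theta^{-15\delta}\rceil,\\
l_0\sinh Y=v\tau_0,\qquad k=\lceil\theta^{-2\delta}\rceil l_0 .
\end{gathered}
\end{equation}
Thus $k\sinh Y=v\tau$. Let $K$ be the even integer nearest to $k\cosh Y+\tau_0$, and let $K_0=K-k\cosh Y$. Since $\nu=32\delta<1/2$,
\begin{equation}
\begin{gathered}
K\asymp\theta^{-1-\delta},\quad K_0\asymp\theta^{-1+\delta},\quad e^Y\asymp\theta^{-1+16\delta},\\
k\asymp\theta^{-17\delta},\qquad ke^{-\nu Y}\lesssim\theta^{7\delta}.
\end{gathered}\label{scales}
\end{equation}

\subsection{\label{Chiral}Right and left movers}

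Put $Q_\pm=Q(\tm(\pm Y)^k)$. The central estimate is the following. {\it For every translation-invariant state $\omega$ with $e-e_0\le\theta^2$ and $m=\omega(S^z_0)$,}
\begin{equation}
\omega(Q_\pm)=Km+\int_0^{\pm\tau}\omega(j(t))\,dt+O(\Lambda^{5/2}).\label{chiral}
\end{equation}
In other words, $Q_\pm$ measure the chiral densities $m\pm J/v$. We treat the upper sign. The lower one follows from the same argument with $\zeta\to-\zeta$.

Restrict $\omega$ to $N=2\lceil\Lambda^2K\rceil$ sites and close them into a ring, with the flux opposite to the junction. By Eq.~\eqref{Qk} and the Lieb-Robinson bound~\cite{LR}, the junction has a negligible effect on the terms of Eq.~\eqref{chiral}. Define
\begin{equation}
G=\tm(0)^Ke^{-i\tau(H-Ne_0)}\tm(Y)^{-k}.
\end{equation}
By Eq.~\eqref{cocycle}, it suffices to show that $\langle Q(G)\rangle=O(\Lambda^{5/2})$ in the state reached by applying $\tm(Y)^k$. We factorize $G$ into operators which almost always act trivially.

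\subsubsection{A product formula}

With $r=\tanh(Y/2)$, consider
\begin{equation}
\beta(\zeta)=\zeta^Ke^{v\tau(\zeta-1/\zeta)/2}\Big(\frac{1-r\zeta}{\zeta-r}\Big)^k.
\end{equation}
On the unit circle $\beta(e^{ip})=e^{i\varphi(p)}$, where $\varphi$ is odd and
\begin{equation}
\varphi'(p)=K_0+\frac{k\sinh^2Y\sin^2p}{\cosh Y-\sinh Y\cos p}\in[K_0,2K].\label{phi}
\end{equation}
For $|\im p|\le e^{-Y}$ we have $|\varphi''|\lesssim Ke^Y\ll K_0^2/\Lambda$. So $\varphi'$ has a small relative variation over complex distances of order $\Lambda/K_0$. The inverse function $p(w)$ is therefore analytic for $|\im w|\le2\Lambda$, with $p(w)-p(\re w)\simeq i\im w/\varphi'$.

Fix a real $\Phi$ and a joint eigenvector. By Eq.~\eqref{inv}, $\lambda$ has no zero for $|\zeta|\le1-\Lambda/(10K)$. The same equation and the trivial bound $|\lambda|\le C^N$ give $\big|\ln|\lambda|\big|\lesssim N$ there. By the Borel-Carath\'eodory inequality, $f=\ln\lambda$ is bounded by a power of $K$ for $|\zeta|\le1-\Lambda/(5K)$.

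The image of the line $\im w=\Lambda$ under $\zeta=e^{ip(w)}$ encloses $0$ and $r$. Taking residues in $\zeta$ over one period,
\begin{equation}
\int\frac{dw}{2\pi}f=\oint\frac{d\ln\beta}{2\pi i}f=Kf(0)+\frac{v\tau}{2}f'(0)-kf(r).
\end{equation}
By (i), the right side is a logarithm of the eigenvalue of $G$.

The integrand on the left has period $2\pi(K-k)$ and is analytic for $|\im w-\Lambda|\le\Lambda/2$. The trapezoidal rule with nodes $w=(2j-1)\pi+i\Lambda$ thus has an error $K^Ce^{-\Lambda/2}$. As $K-k$ is even, the nodes form conjugate pairs $y_j,\bar y_j$, with $\im y_j<0$. The transfer matrices are normal and commute, so
\begin{equation}
G=\prod_jV_j,\qquad V_j=\tm(y_j)\tm(\bar y_j),\label{product}
\end{equation}
with negligible error in norm for every real $\Phi$.

By Eq.~\eqref{inv}, the eigenvalue of $V_j$ is
\begin{equation}
\lambda(y_j)/\lambda(\bar y_j-i\pi)=\lambda(y_j)/\overline{\lambda(y_j)},\label{phase}
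\end{equation}
so $V_j$ is unitary up to a negligible error. Both sides of Eq.~\eqref{product} have second $\Phi$-derivatives of order $K^2$. Their first derivatives therefore also differ negligibly.

\subsubsection{Most factors are trivial}

Set $p_c=\Lambda^2/K_0$. Where $|\sin p|\lesssim p_c$, Eq.~\eqref{phi} gives $\varphi'-K_0\lesssim Ke^{2Y}p_c^2\ll K_0$. This region contains $O(\Lambda^2)$ nodes, for which we just use $\|V_j-1\|\lesssim1$.

The other nodes have the form $y_j=x_j-i\pi/2+i\epsilon_j$, with
\begin{equation}
e^{|x_j|}\lesssim\frac1{p_c},\qquad \epsilon_j\simeq\frac{\Lambda}{\varphi'|\sin p|}\lesssim\frac1\Lambda .
\end{equation}
Neighboring $x_j$ are spaced by about $2\pi\epsilon_j/\Lambda$. We group them into $O(\Lambda^{1/2})$ windows $|x_j-x|\le1/10$. Within a window $\epsilon_j$ varies by a bounded factor. Property (iii) applies at each center $x$, because $Np_c\gtrsim\theta^{-2\delta}$.

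We use Landau's lemma, together with Jensen's formula~\cite{Titchmarsh}. Suppose that $|\lambda|\le e^{\mathcal N}|\lambda(y_0)|$ in a disc of radius $\rho$ about $y_0$, with $\mathcal N\ge1$. Then $\lambda$ has $O(\mathcal N)$ zeros $z$ within distance $\rho/2$ of $y_0$, and within distance $\rho/4$
\begin{equation}
\frac{\lambda'(y)}{\lambda(y)}=\sum_z\frac1{y-z}+O(\mathcal N/\rho).
\end{equation}
By (i) and Eq.~\eqref{lower}, we may take $\rho=\pi/2$ and $\mathcal N\asymp C+X(x;\Phi)$.

The phase in Eq.~\eqref{phase} is the imaginary part of the integral of $\lambda'/\lambda$ along a vertical segment of length $2\epsilon_j$. Consequently
\begin{equation}
|V_j-1|\lesssim\epsilon_j\mathcal N+\sum_z\min\Big(1,\frac{\epsilon_j}{|x_j-\re z|}\Big).
\end{equation}
The sum over one window is $O(\mathcal N\Lambda\ln K)$.

Define the positive operators $B_j=\sum_{\Phi=0,\pm\pi/2}|V_j(\Phi)-1|$. Using the first statement of (iii), we obtain the operator inequality
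\begin{equation}
\sum_jB_j\lesssim\Lambda^2+\Lambda^{3/2}\sum_{\text{windows}}[C+X(x;0)].\label{sumB}
\end{equation}
Since $N\theta^2/p_c\asymp KK_0\theta^2\asymp1$, Eq.~\eqref{count} bounds the expectation of the right side by $C\Lambda^2$. This remains true after we act with $\tm(Y)^k$ and any of the $V_j(0)$, because they commute with $X(x;0)$.

\subsubsection{Charge carried by the factors}

Each $V_j(\Phi)$ is a linear combination of $1$ and $e^{\pm i\Phi}$, so
\begin{equation}
\partial_\Phi V_j(0)=\tfrac12[V_j(\pi/2)-1]-\tfrac12[V_j(-\pi/2)-1].
\end{equation}
Write $V_j(0)^{-1}=1+[V_j(0)^{-1}-1]$. The operators $V_j(\Phi)-1$ are normal and bounded, so the Schwarz inequality gives $|\langle Q(V_j)\rangle|\lesssim\langle B_j\rangle$ in any state.

The factors commute, and we may apply them in any order. When $s$ of them remain, Eq.~\eqref{sumB} shows that one has $\langle B_j\rangle\lesssim\Lambda^2/s$ in the current state. We apply that one next. By Eq.~\eqref{cocycle},
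\begin{equation}
|\langle Q(G)\rangle|\lesssim\Lambda^2\sum_{s\le K}\frac1s\lesssim\Lambda^{5/2}.
\end{equation}
This proves Eq.~\eqref{chiral}.

\subsection{\label{Long}The long-time limit}

We next construct a symmetry that keeps the charge of right movers and reverses that of left movers. Let $U$ and $W$ be unitaries on an additional Hilbert space, with $UW=e^{-i\mu/2}WU$. A shift and a phase on $\ell^2(\mathbb Z)$ will do. For real $\xi$ define the unitary
\begin{equation}
L(\xi)=\frac{W^{\sigma^z}}{\sqrt{2\cosh\xi}}\begin{pmatrix}e^{\xi/2}&e^{-\xi/2}\\-e^{-\xi/2}&e^{\xi/2}\end{pmatrix}U^{\sigma^z}.
\end{equation}
Its entries are multiples of $a=WU$, $b=WU^{-1}$, $c=-W^{-1}U$ and $d=W^{-1}U^{-1}$. They obey $[a,d]=[b,c]=0$ and
\begin{equation*}
ba=e^{i\mu}ab,\ \ ac=e^{i\mu}ca,\ \ db=e^{i\mu}bd,\ \ cd=e^{i\mu}dc.
\end{equation*}
Entry by entry, these relations give~\cite{BS}
\begin{equation}
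R_{12}(y)L_1(\nu y)L_2(0)=L_2(0)L_1(\nu y)R_{12}(y).\label{RLL}
\end{equation}

On an open chain of $n$ sites put $\Psi=L_n(0)^{-1}\cdots L_1(0)^{-1}$. Iterating Eq.~\eqref{RLL}, and differentiating it at $y=0$, we find respectively
\begin{align}
T_a(y)\Psi&=L_a(\nu y)^{-1}\Psi\,T_a(y)L_a(\nu y),\label{TPsi}\\
\Psi^\dagger(H+b_n)\Psi&=H+b_1.\label{HPsi}
\end{align}
Here $b_1$ and $b_n$ are bounded and Hermitian. Each acts only on the additional space and on one end site.

We have $L\sigma^zL^{-1}=\sigma^z\tanh\xi+O(e^{-|\xi|})$. For operators far from both ends, Eq.~\eqref{TPsi} therefore implies
\begin{equation}
\|\Psi^\dagger P(\pm Y)\Psi\mp P(\pm Y)\|\lesssim e^{-\nu Y}.
\end{equation}
A bound on $\|\Psi^\dagger O\Psi\mp O\|$ passes unchanged to $\alpha_y(O)$ by Eq.~\eqref{TPsi}, and to $O(t)$ by Eq.~\eqref{HPsi}. The corrections vanish with the distance to the ends. Hence, for each $t$,
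\begin{equation}
\|\Psi^\dagger Q_\pm(t)\Psi\mp Q_\pm(t)\|\lesssim ke^{-\nu Y}\ll1.\label{flip}
\end{equation}

Let $\omega$ be as in Sec.~\ref{Chiral}, and put the additional space in any fixed state. We define the dual state $\tilde\omega$ as a limit point, for $n\to\infty$, of the spatial averages of $O\mapsto\langle\Psi^\dagger O\Psi\rangle$. It is translation invariant. By Eq.~\eqref{HPsi} it has the same energy density as $\omega$. Let $\tilde m=\tilde\omega(S^z_0)$.

Equation~\eqref{chiral} applies to both states at all times, and gives
\begin{align*}
\tilde\omega\big(Q_+(t)+Q_-(t+\tau)\big)&=2K\tilde m+O(\Lambda^{5/2}),\\
\omega\big(Q_+(t)-Q_-(t+\tau)\big)&=2\!\int_t^{t+\tau}\!\!\omega(j(t'))dt'+O(\Lambda^{5/2}).
\end{align*}
By Eq.~\eqref{flip}, the left sides differ by $o(1)$. We conclude that, for all $t$,
\begin{equation}
\int_t^{t+\tau}\omega(j(t'))\,dt'=K\tilde m+O(\Lambda^{5/2}).\label{conserved}
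\end{equation}

To sum up, in every translation-invariant state with $e-e_0\le\theta^2$, the coarse-grained current is tied to the conserved density of the dual state. For the quench, it remains to compute $F(\tau)$.

\subsection{\label{Early}Intermediate times}

We work on a ring and let $N\to\infty$ at fixed $\theta$. A profile of scale $n$ is a function $f_x=(b_{x-1}+2b_x+b_{x+1})/4$, where $b$ is real, bounded, supported on $O(n)$ sites and has slope $O(1/n)$. For $A_f=\sum_xf_xS^z_x$, Appendix~\ref{AppG} shows that
\begin{equation}
A_f^2\lesssim1+n(H-E_0).\label{fluct}
\end{equation}

Take $f_x=x/n$ for $|x|\le n/2$. The vector $\psi=e^{i\theta nA_f}\Omega$ reproduces $\omega_\theta$ in that interval, and its excitation energy is $O(n\theta^2)$. Take a second profile that rises from $0$ to $1$ within $|x|\le n/4$, and starts to fall only at a distance $n$ from the support of $f$. Call the corresponding operator $A$.

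By spin-flip symmetry, no charge is transported on average in the ground state. For any $g$ whose range is a small fraction of $n$, the continuity equation then gives
\begin{equation}
\langle g\psi|A|g\psi\rangle=q(g),\qquad q(g):=\omega_\theta(Q(g)).\label{height}
\end{equation}

{\it Times of order $\tau_0$} -- Choose $n$ to be a large constant times $\tau_0$, so that $\theta n\asymp\theta^\delta$. The excitation energy of $A_f\Omega$ is $\frac12\langle[A_f,[H,A_f]]\rangle=O(1/n)$. Equation~\eqref{fluct} thus bounds both $\|A_f\Omega\|$ and $\|A_f^2\Omega\|$. It follows that
\begin{equation}
\chi:=\psi-\Omega=i\theta nA_f\Omega+O(\theta^{2\delta}),\label{expand}
\end{equation}
and that $\|\chi\|+\|A(t)\chi\|\lesssim\theta^\delta$. Inserting this in Eq.~\eqref{height}, we obtain for $0<t\le2\tau_0$
\begin{equation}
F(t)=\theta t\bar D(t)+O(\theta^{2\delta}).\label{short}
\end{equation}

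{\it Times up to $\tau$} -- Now choose $n=\lceil\Lambda^2K\rceil$, and put $u=\sinh Y/v$. For even $0\le l,l'\le k$ we compare
\begin{equation*}
g=\tm(Y)^l\tm(-Y)^{l'},\quad g_0=\tm(0)^{s}e^{-i(l-l')u(H-Ne_0)},
\end{equation*}
where $s$ is the even integer nearest to $(l+l')\cosh Y$.

Below the excitation energy $E=\theta^{1-8\delta}$, Eq.~\eqref{spec} shows that $g$ and $g_0$ differ by $O(kE^3e^{3Y}+E)=O(\theta^{7\delta})$. The weight of $\psi$ above this energy is $O(n\theta^2/E)=O(\Lambda^2\theta^{7\delta})$. So $\|(g-g_0)\psi\|\lesssim\Lambda\theta^{7\delta/2}$. By Eq.~\eqref{fluct}, both $\|Ag\psi\|$ and $\|Ag_0\psi\|$ are $O(\Lambda^2\theta^{-\delta})$. Translations transport no charge at half filling, and Eq.~\eqref{height} yields
\begin{equation}
q(g)=F((l-l')u)+O(\theta^{2\delta}).\label{qF}
\end{equation}

On the other hand, $\|[R_{ab}(2Y),\sigma^z_a]\|\lesssim e^{-2\nu Y}$. Equation~\eqref{RTT} then gives $\|\alpha_{-Y}(P(Y))-P(Y)\|\lesssim e^{-2\nu Y}$. With Eqs.~\eqref{cocycle} and \eqref{Qk},
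\begin{equation}
q(g)=q(\tm(Y)^l)+q(\tm(-Y)^{l'})+O(k^2e^{-2\nu Y}).
\end{equation}
Applying Eq.~\eqref{qF} to all three terms and using Eq.~\eqref{scales}, we get
\begin{equation}
F((l-l')u)=F(lu)+F(-l'u)+O(\theta^{2\delta}).
\end{equation}
Take $l'=l_0$ and let $l$ run over the multiples of $l_0$. Since $l_0u=\tau_0$, for integers $1\le s\le\tau/\tau_0$
\begin{equation}
F(s\tau_0)=s\,[F(\tau_0)+O(\theta^{2\delta})].\label{linear}
\end{equation}

The case $s=2$ and Eq.~\eqref{short} give $\bar D(2\tau_0)-\bar D(\tau_0)=O(\theta^\delta)$. This holds for every large $\tau_0=\theta^{-1+\delta}$. Summing over successive doublings, we find $\bar D(\tau_0)=D+O(\theta^\delta)$. The case $s=\tau/\tau_0$ now reads
\begin{equation}
F(\tau)=D\theta\tau+O(1).\label{first}
\end{equation}
Together with Eq.~\eqref{conserved}, this proves Eq.~\eqref{main}.

\subsection{The Drude weight}

We finally prove the converse of Eq.~\eqref{SS}. Replace the quench by $r$ twists of strength $\theta/r$, applied at fixed times $t_i\le0$. Adding up the work done by these pulses gives
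\begin{equation}
e-e_0=\frac{\theta^2}{2r^2}\sum_{i,i'}D(t_i-t_{i'})+O(\theta^3).
\end{equation}
Given $\epsilon>0$, we spread the $t_i$ densely over a long interval, so that $e-e_0\le(D+\epsilon)\theta^2/2$ for small $\theta$. As $D\le D(0)\le1/2$, Eq.~\eqref{conserved} applies.

The derivation of Eq.~\eqref{first} also applies, with $\psi=\prod_ie^{i\theta nA_f(t_i)/r}\Omega$ and constants depending on the $t_i$. Two points need checking. First, the excitation energy is a non-negative function of the strength of a pulse, with second derivative $O(n)$. Each pulse thus raises its square root by $O(\theta\sqrt n)$. Second, the analogue of Eq.~\eqref{expand} follows pulse by pulse from Eq.~\eqref{fluct}.

Since $K/\tau\to v$, the dual state has $\tilde m=D\theta/v+o(\theta)$. Its energy density is at least $e(\tilde m)$, so Eq.~\eqref{YY} gives $(\pi-\mu)D^2/v\le(D+\epsilon)/2$. Letting $\epsilon\to0$ and using Eq.~\eqref{SS}, we obtain Eq.~\eqref{Dvalue}.

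\section{\label{Conclusion}Conclusion}

For $-1<\Delta<0$, a weak flux quench produces a current that persists for all times. Its coarse-grained value is the LR one, with a relative error bounded by a power of the flux. The reason is that at low energy the current is proportional to the particle density of a dual state, and this density is conserved.

The exponent $\delta$ is not optimized and we have not estimated $\theta_*$, so Eq.~\eqref{main} cannot be compared quantitatively with the data of Ref.~\onlinecite{NMO}. The bound weakens as $\Delta\to-1$, which is consistent with the strong nonlinearities found there. Determining the leading correction to $D\theta$ remains open, as does the convergence of $J(t)$ without averaging. The proof does not cover $\Delta\le-1$, nor attractive interactions, for which the derivation of Eq.~\eqref{mix} fails.

\appendix

\section{\label{AppT}Properties of the transfer matrix}

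{\it Normalization} -- We use Baxter's partition function per site~\cite{Baxter},
\begin{equation}
\begin{gathered}
\kappa(y)=\sinh(\nu y+i\mu)\exp\Big[i\!\int_0^\infty\!\frac{dq}{q}\gamma(q)\sin(q\nu y)\Big],\\
\gamma(q)=\frac{\sinh[(\pi-\mu)q/2]}{\sinh(\pi q/2)\cosh(\mu q/2)} .
\end{gathered}\label{kappa}
\end{equation}
It obeys $\kappa(-y-i\pi)=\kappa(y)$ and extends without zeros to $-2\pi<\im y<\pi$. The matrix $R$ is bounded on closed substrips, and
\begin{equation*}
R(\bar y)^\dagger=R(-y)=R(y)^{-1},\quad R(-y-i\pi)=-\sigma^y_aR(y)^{t_a}\sigma^y_a .
\end{equation*}
For even $N$ it follows that $\tm(y-i\pi)=\tr_a[e^{i\Phi\sigma^z_a/2}T_a(y)]^{-1}=\tm(\bar y)^\dagger$. On both edges of the strip $\tm$ is the partial trace of a unitary, so the maximum principle gives $\|\tm\|\le2$.

The ground-state energy density is $e_0=\frac14\cos\mu-\frac12\sin\mu\int_0^\infty\gamma(q)dq$~\cite{YY}. Hence $ivR(0)R'(0)=h-e_0$, which completes (i).

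{\it Loss of memory} -- The $3\times3$ matrix $M$ in Eq.~\eqref{mix} is a product of one-site matrices. Put $\xi=\nu y$, $s=\sinh\xi$ and $w=\sin\mu$. In the basis $(\sigma_a^+,\sigma_a^z,\sigma_a^-)$, the one-site matrix is $s/(s^2+w^2)$ times
\begin{equation}
\begin{pmatrix}
\sinh(\xi-i\mu\sigma^z)&iw\cos\mu\,\sigma^+&0\\
2iw\sigma^-&s&-2iw\sigma^+\\
0&-iw\cos\mu\,\sigma^-&\sinh(\xi+i\mu\sigma^z)
\end{pmatrix}.
\end{equation}
Rescale the middle basis vector so that both off-diagonal amplitudes become $w'=w\sqrt{2\cos\mu}$. This number is real because the interaction is repulsive. The matrix then splits into the blocks
\begin{equation}
\sinh(\xi+i\mu),\qquad\begin{pmatrix}\sinh(\xi-i\mu)&\pm iw'\\\pm iw'&\sinh\xi\end{pmatrix}.
\end{equation}

We have $w'^2=\sin^2(3\mu/2)-\sin^2(\mu/2)$. On the line $\im\xi=\mu/2$, each block is therefore $|\sinh(\xi+i\mu)|$ times a unitary, and the prefactor has the inverse modulus. So $M$ is unitary on $\im y=\pi/2$ in the rescaled basis. Taking adjoints of its entries bounds them on $\im y=-\pi/2$ as well.

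The matrix $M$ is bounded and analytic between these lines, with a zero of order $n$ at $y=0$. Since $|\zeta|=1$ on both lines, the maximum principle for $M/\zeta^n$ gives Eq.~\eqref{mix}. A flux only multiplies $M$ by a rotation. The identity $\tr T^{-1}\tr T=1+\sum_\alpha M^{\alpha\alpha}$ then gives Eq.~\eqref{inv}.

{\it Counting spinons} -- For real $y$ let $\Theta_a=iT_a^{-1}\partial_yT_a$ and $\bar\Theta=\frac12\tr_a\Theta_a$. Differentiating Eq.~\eqref{RTT} at $y=y'$ gives $\Theta_a=T_b\Theta_bT_b^{-1}+O(1)$, uniformly in $y$ and in the length. The first term does not act on $a$, so $\Theta_a=\bar\Theta+O(1)$.

It follows that $\bar\Theta$ is additive up to $O(1)$ when two segments are joined. Its expectation on $n$ sites of a translation-invariant state is thus $n\varrho(y)+O(1)$ for some $\varrho$, and $\varrho(0)=(e-e_0)/v$. Cutting the ring at the junction and at the flux, we also get $X(x;\Phi)=\bar\Theta_{\rm I}+\bar\Theta_{\rm II}+O(1)$. This proves the first statement of (iii). It also reduces Eq.~\eqref{count} to $\varrho(x)\le e^{|x|}\varrho(0)$.

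Consider $u_N(y)=-N^{-1}\langle\ln|\tm(y)|\rangle$. In the strip it is superharmonic, symmetric about the middle line, and at least $-N^{-1}\ln2$. By Eq.~\eqref{inv}, it is harmonic and bounded on compact subsets of $|\im y|<\pi/2$ for large $N$, and it tends to zero on the real axis. A subsequential limit therefore has the Riesz representation
\begin{multline}
u(x-i\eta)=(c_+e^x+c_-e^{-x})\sin\eta\\-\int d\sigma(x')\ln\Big|\tanh\Big(\frac{x-x'-i\eta}{2}+\frac{i\pi}4\Big)\Big|,
\end{multline}
with $c_\pm\ge0$ and $d\sigma\ge0$. Its $\eta$-derivative at $\eta=0$ is
\begin{equation}
\varrho(x)=c_+e^x+c_-e^{-x}+\int\frac{d\sigma(x')}{\cosh(x-x')}\le e^{|x|}\varrho(0).
\end{equation}

To prove Eq.~\eqref{lower}, let $2e^{-a}$ be the maximum of $|\lambda|$ on the stated segment, so that $a\ge0$. Bound $\ln|\lambda(x-i\eta)|$ by its boundary values on the half strip $-\pi/2<\im y<0$, with $\eta=1/N$. The segment has harmonic measure of order $\eta$. On $[x-1,x+1]$ we have $\ln|\lambda|=o(\eta)$, by Eq.~\eqref{inv}. The rest of the boundary has measure $O(\eta)$, and $|\lambda|\le2$ there. Hence $\ln|\lambda(x-i\eta)|\le\eta(C-a/C)$.

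Near $x$ the derivatives of $\ln\lambda$ are $O(N)$, so the left side equals $-\eta X+O(\eta)$. This gives $a\lesssim C+X$, as required.

{\it Low-energy spectrum} -- Take a sequence of eigenvalues with $E_a-E_0\le E$ and $N\to\infty$. Since $E_0\le Ne_0$ (Appendix~\ref{AppG}), they have $X(0)\le E/v$. By (i), a subsequence converges in the strip. By Eq.~\eqref{lower}, the limit is not identically zero.

Equation~\eqref{inv} confines its zeros to the middle line. Together with the Poisson representation of the positive harmonic function $\ln(2/|\lambda|)$ in the half strip, it also extends the convergence across the real axis. The limit is thus an inner function, analytic on both edges and real on the middle line. Its canonical factorization~\cite{Garnett} is
\begin{equation}
\pm e^{-ic_+e^y+ic_-e^{-y}}\prod_h\Big[\pm\tanh\Big(\frac{y-x_h}2+\frac{i\pi}4\Big)\Big].
\end{equation}
Here $c_\pm\ge0$ and $c_++c_-+\sum_h1/\cosh x_h=\lim X(0)\le E/v$.

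Up to a sign, a factor with $\pm x_h>0$ equals $\exp[\mp2i\arctan e^{\pm(y-x_h)}]$. Expanding it gives Eq.~\eqref{spec}, with $E_\pm=c_\pm+2\sum_{\pm x_h>0}e^{-|x_h|}$. The estimate is uniform because the sequence was arbitrary.

\section{\label{AppG}Ground-state inequalities}

A rotation of every other spin brings $h$ to the form $-\sum_\alpha O^\alpha\otimes O^\alpha$, with the real matrices $S^x$, $iS^y$ and $\sqrt{\cos\mu}\,S^z$. The chain is thus reflection positive.

Expanding the partition function in the bond terms gives $Z_N=\operatorname{Tr}\mathcal K^N$. The kernel $\mathcal K$ is the one-site trace of the time-ordered insertions from the two adjacent bonds, and it is real and symmetric. So $Z_{2N}\le Z_N^2$ for even $N$. At zero temperature, iterating this inequality gives $E_0\le Ne_0$.

Reflection positivity also gives the Gaussian domination bound~\cite{RP}. For real $b_x$ and $d_x=b_x+b_{x+1}$,
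\begin{equation}
H-E_0\ge\cos\mu\sum_x\Big[d_x(S^z_x+S^z_{x+1})-\frac{d_x^2}2\Big].
\end{equation}
Write $\mathcal E[\chi]=\langle\chi|H-E_0|\chi\rangle$. Optimizing over multiples of $b$, we find for a profile of scale $n$
\begin{equation}
\langle\chi|A_f|\chi\rangle^2\lesssim n\,\mathcal E[\chi]\,\|\chi\|^2.\label{GD}
\end{equation}

Choose smooth real functions with $\sum_i\phi_i^2=1$ and $\sum_i\phi_i'^2\lesssim1$. Let $\phi_0$ be supported in $[-2,2]$, and $\phi_{\pm i}$ in $\pm[2^{i-1},2^{i+1}]$ for $i\ge1$. For $\chi_i=\phi_i(A_f)\chi$ with $i\ne0$, Eq.~\eqref{GD} gives $4^{|i|}\|\chi_i\|^2\lesssim n\mathcal E[\chi_i]$.

A hop across the bond $(x,x+1)$ changes $A_f$ by $\pm(f_{x+1}-f_x)$. The standard localization identity therefore gives
\begin{equation}
\sum_i\mathcal E[\chi_i]\le\mathcal E[\chi]+C\|\chi\|^2\sum_x(f_{x+1}-f_x)^2.
\end{equation}
The last sum is $O(1/n)$. Summing the previous bound over $i$ proves Eq.~\eqref{fluct}.

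\end{document}
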